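\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Lower bounds in the Ax--Kochen theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every large $d$, Artin's conjecture on forms of degree $d$ fails over $\bQ_p$ for all primes $p\le \sqrt d/21$, and that it fails over some $2$-adic field whose residue field has $d^{1-o(1)}$ elements.
\end{abstract}
\maketitle

\section{Introduction}
An old problem about a $p$-adic field $K$ is to decide how many variables force a form of degree $d$ over $K$ to have a nontrivial zero. Are $d^2+1$ variables always enough? If not, for which fields do they fall short? Artin conjectured that they always suffice \cite{Art}, and this is true for $d\le 3$. Call $K$ \emph{exceptional in degree $d$} if some form of degree $d$ in more than $d^2$ variables over $K$ has only the trivial zero. The theorem of Ax and Kochen \cite{AxK} says that, for each $d$, only finitely many of the fields $\bQ_p$ are exceptional.

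One would like to know how large the exceptions can be. Brown \cite{Brn} bounded the exceptional primes by a tower of exponentials in $d$. Much more is known in degrees $5$, $7$ and $11$, through the method of Birch, Laxton and Lewis \cite{LL}: there the residue field of an exceptional field has at most $9$, $679$ and $7393$ elements respectively \cite{Dum,BK}.

In the opposite direction, Terjanian \cite{Ter} found that $\bQ_2$ is exceptional in degree $4$, and Browkin \cite{Bro} that every $\bQ_p$ is exceptional in some degree. Arkhipov and Karatsuba \cite{AK}, Lewis and Montgomery \cite{LM} and Brownawell \cite{Brw} produced examples with a nearly exponential number of variables, and Alemu \cite{Ale} treated finite extensions of $\bQ_p$. In these constructions the degree is chosen to suit the field: it is even and divisible by $q-1$, where $q$ is the order of the residue field. They therefore give no lower bound that is valid for every $d$, and none at all for odd $d$; see \cite{HB,Zah}.

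Our goal is to fix an arbitrary degree first, and to find exceptional fields whose residue field is as large as possible in terms of it.

\begin{theorem}[Corollaries \ref{cor primes} and \ref{cor fields}]\label{thm intro}
There is an absolute constant $C$ such that the following hold for every sufficiently large integer $d$.
\begin{enumerate}
\item For every prime $p\le \sqrt d/21$, the field $\bQ_p$ is exceptional in degree $d$.
\item Every unramified extension of $\bQ_2$ whose residue field has at most $d/(\log d)^C$ elements is exceptional in degree $d$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem constrains two kinds of positive result. By (1), the exceptional set of Ax and Kochen has $\gg\sqrt d/\log d$ elements, and any effective version of their theorem needs $p\gg\sqrt d$. By (2), any theorem of Laxton--Lewis type, asserting Artin's conjecture in degree $d$ whenever $q>q_0(d)$, needs $q_0(d)\ge d^{1-o(1)}$. Restricting to odd or prime degrees avoids neither constraint.
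\end{remark}

Both parts follow from statements that are uniform over all $p$-adic fields. Let $K$ have ramification index $e$ over $\bQ_p$, and put $k=1+\lfloor\log_p d\rfloor$. Then $K$ is exceptional in degree $d$ as soon as
\[
d>4\cdot 10^5\,e^4q^2k^3\qquad\text{or}\qquad d\ge q\,(epk)^{C_0},
\]
where $C_0$ is an absolute constant (Theorems \ref{thm one} and \ref{thm two}).

The main point of the proofs is a change in the role of the classical examples. We use them only to point at a block of variables which is primitive, and we then evaluate a norm form on that block. The norm form can have any degree, so no congruence condition on $d$ remains. The degree spent on pointing depends only logarithmically on the size of the blocks, and this is the source of the uniformity in $K$.

\subsection*{What remains open}
We prove lower bounds only, and we do not determine the order of magnitude of the largest exceptional prime. In particular, we do not know whether a prime $p>d$ can be exceptional in degree $d$, or whether the exponent $1/2$ in Theorem \ref{thm intro}(1) can be raised when $d$ is prime.

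\subsection*{Organization of the paper}
Section \ref{sec gauges} introduces gauges, and constructs them with explicit dependence on the field. In Section \ref{sec selectors} we use gauges to build selectors, the forms that point at a block. Section \ref{sec one} contains the bound that is quadratic in $q$, and Section \ref{sec two} the bound that is almost linear in $q$. Section \ref{sec examples} works out two cases by hand; the second one supplies the constant $21$.

\subsection*{Conventions}
Throughout, $K$ is a finite extension of $\bQ_p$, with ring of integers $\cO$, uniformizer $\pi$ and residue field of order $q$. The valuation $v$ is normalized by $v(\pi)=1$, and $e=v(p)$. For a vector $z$, we write $v(z)$ for the least valuation of its coordinates, and we call $z$ \emph{primitive} if $v(z)=0$. A form, or a tuple of forms, is \emph{anisotropic} if it vanishes only at the origin. For $d\ge2$, we denote by $\varphi_d(K)$ the supremum of the number of variables of an anisotropic form of degree $d$. Thus $K$ is exceptional in degree $d$ exactly when $\varphi_d(K)>d^2$.

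\section{Norm forms and gauges}\label{sec gauges}
This section collects the two kinds of forms from which everything else is built. Norm forms measure the valuation of a vector exactly, but they have few variables. Gauges measure it up to a bounded error, and they can have very many.

\subsection{Norm forms}
Let $1\le n\le b$. Write the norm of the unramified extension of $K$ of degree $b$ in an integral basis, and set $b-n$ of the variables equal to zero. This gives a form $N_b$ of degree $b$ in $n$ variables, with coefficients in $\cO$, such that
\[
v(N_b(z))=b\,v(z).
\]
The nonzero terms of $\sum_{i=0}^{b-1}\pi^iN_b(z^i)$ have distinct valuations, where the $z^i\in K^b$ are independent vectors of variables. Hence
\begin{equation}\label{eq square}
\varphi_b(K)\ge b^2.
\end{equation}

\subsection{Gauges}
\begin{definition}
Let $r,a,c$ be positive integers with $c\le a$. A \emph{gauge of type $(r,a,c)$} on $K^n$ is a tuple $G$ of $r$ forms of degree $a$, with coefficients in $\cO$, such that $v(G(z))<c$ for every primitive $z\in K^n$.
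\end{definition}

Setting some variables equal to zero in a gauge gives a gauge of the same type. By homogeneity, $a\,v(z)\le v(G(z))<a\,v(z)+a$ for $z\neq0$. Therefore, for nonzero $z$ and $y$,
\begin{equation}\label{eq monotone}
v(G(z))\le v(G(y))\quad\Longrightarrow\quad v(z)\le v(y).
\end{equation}

We construct gauges from power sums. The interpolation argument, and the device of multiplying the power sums in pairs, come from \cite{AK,LM,Brw}; see \cite{Ale} for extensions of $\bQ_p$. We give the proofs because we need the dependence on $K$. For the rest of this section, put $\nu=\lceil 3e/(p-1)\rceil$.

\begin{lemma}\label{lem h}
There is a positive multiple $h$ of $q-1$, with $h\le 27eq$, such that $v(u^h-1)\ge\nu$ for every $u\in\cO^\times$.
\end{lemma}
\begin{proof}
If $\nu=1$, take $h=q-1$. Assume that $\nu>1$, so that $p\le 3e$. If $v(x-1)\ge t\ge1$, the binomial theorem gives $v(x^p-1)\ge\min(pt,t+e)$. By induction,
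\[
v\bigl(u^{(q-1)p^w}-1\bigr)\ge\min(p^w,e+1).
\]
If $p\ge5$, then $\nu\le e$. We take $h=(q-1)p^w$, with $w$ least such that $p^w\ge\nu$, and we have $p^w<p\nu\le 7e$.

If $p\le3$, let $w$ be least such that $p^w\ge e$. Each further $p$-th power increases the lower bound on the valuation by $e$. Since $\nu\le3e$, we can take $h=(q-1)p^{w+2}$, and $p^{w+2}<p^3e\le27e$.
\end{proof}

We fix such an $h$ from now on.

\begin{lemma}\label{lem interpolation}
Let $r,\mu,t$ be positive integers with $v\bigl((2r-1)!\,t\bigr)<\mu r$, and let $u_1,\dots,u_t\in1+\pi^\mu\cO$. Among any $2r$ consecutive positive integers $j$, fewer than $r$ satisfy
\[
v(u_1^j+\dots+u_t^j)\ge\mu r .
\]
\end{lemma}
\begin{proof}
Suppose that $J$ is a set of $r$ such integers. For $j\in J$, put
\[
\lambda_j=\prod_{j'\in J\smallsetminus\{j\}}\frac{j'}{j'-j}.
\]
By Lagrange interpolation, $\sum_j\lambda_jf(j)=f(0)$ for every polynomial $f$ of degree less than $r$. Taking $f(X)=\binom Xi$ for $0\le i<r$, we find
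\[
\sum_{j\in J}\lambda_jY^j\equiv1\pmod{(Y-1)^r}\qquad\text{in }\bQ[Y].
\]
Let $\Delta=(2r-1)!$. The product $\prod_{j'\ne j}(j'-j)$ divides $\alpha!\,\beta!$ for some $\alpha,\beta$ with $\alpha+\beta=2r-1$, so $\Delta\lambda_j\in\bZ$. As $(Y-1)^r$ is monic, the congruence holds in $\bZ[Y]$ after multiplication by $\Delta$. Substituting $Y=u_i$ and summing over $i$ gives
\[
\sum_{j\in J}\Delta\lambda_j\,(u_1^j+\dots+u_t^j)\equiv\Delta t\pmod{\pi^{\mu r}}.
\]
The left side is divisible by $\pi^{\mu r}$ and the right side is not, a contradiction.
\end{proof}

\begin{proposition}\label{prop gauge}
Let $k\ge1$ and $n<p^k$. There are positive integers $r\le3ek$ and $c\le12ek$, and an odd integer $T_0$ with $r\le T_0\le24ek$, such that $K^n$ has a gauge of type $(r,hT,c)$ for every odd $T\ge T_0$.

In particular, $K^n$ has a gauge of type $(r,a,c)$ with $a\le648e^2qk$.
\end{proposition}
\begin{proof}
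Put $r=\lceil3ek/\nu\rceil$ and $B=\nu r$, so that $r\le3ek\le B<6ek$. Put $c=2B$ and $T_0=4B+1$. Given an odd $T\ge T_0$, write $T=2j_0+2r-1$; then $j_0\ge B$. Let $P_j(z)=\sum_iz_i^{hj}$ and
\[
G=\bigl(P_jP_{T-j}\bigr)_{j_0\le j<j_0+r}.
\]
These are $r$ forms of degree $hT\ge c$.

Let $z$ be primitive, with exactly $t$ unit coordinates, so that $1\le t<p^k$. Let $u_1,\dots,u_t$ be the $h$-th powers of these coordinates. For $j\ge j_0$ we have $P_j(z)\equiv\sum_iu_i^j\pmod{\pi^B}$. Moreover,
\[
v((2r-1)!)\le\frac{2re}{p-1}\le\frac{2B}3,\qquad v(t)<ek\le\frac B3 .
\]
So Lemma \ref{lem interpolation} applies with $\mu=\nu$: fewer than $r$ integers $j\in[j_0,j_0+2r-1]$ have $v(P_j(z))\ge B$. This interval is the disjoint union of the $r$ pairs $\{j,T-j\}$. For one pair both valuations are less than $B$, and so $v(G(z))<2B$.
\end{proof}

In Section \ref{sec two} we will adjust degrees by multiplying anisotropic forms in the same variables, as Ax does in \cite{Ax}. The following corollary provides the factors.

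\begin{corollary}\label{cor fillers}
Let $n<p^k$. For every integer $y\ge4608e^2k^2$, there is an anisotropic form $\Phi_y$ of degree $hy$ in $n$ variables.
\end{corollary}
\begin{proof}
Let $G$ and $G'$ be the gauges of Proposition \ref{prop gauge} for $T=T_0$ and $T=T_0+2$. As $y\ge8T_0^2$ and $r\le T_0$, we have $y-r(2T_0+2)\ge T_0(T_0+2)$. Since $T_0$ and $T_0+2$ are coprime, we can write $y=\rho T_0+\rho'(T_0+2)$ with $\rho,\rho'\ge r$. Take $\Phi_y=N_\rho(G)\,N_{\rho'}(G')$.
\end{proof}

\section{Selecting a block of variables}\label{sec selectors}
We now divide the variables into blocks, and look for forms that single out one block of least valuation. We first do this with a degree proportional to the number of variables (Lemma \ref{lem first}). Inserting gauges then makes the degree much smaller (Corollary \ref{cor selectors}).

\begin{definition}
A \emph{selector} of degree $\sigma\ge0$ on $(K^n)^M$ is a tuple $W=(W_1,\dots,W_M)$ of forms of degree $\sigma$, with coefficients in $\cO$, such that for every nonzero $z=(z_1,\dots,z_M)$:
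\begin{enumerate}
\item $W(z)\ne0$, and exactly one index $j$ satisfies $v(W_j(z))=v(W(z))$;
\item this index satisfies $v(z_j)=v(z)$.
\end{enumerate}
We say that $W$ \emph{selects} $j$ at $z$.
\end{definition}

\begin{lemma}\label{lem first}
If $s\ge(mr-1)(q-1)+1$, then there is a selector $S$ of degree $s$ on $(K^r)^m$ such that $v(S(g))=s\,v(g)$ for all $g\ne0$.
\end{lemma}
\begin{proof}
Number the coordinates $g_1,\dots,g_{mr}$, and put
\[
R_i(g)=g_i^{\,s-(i-1)(q-1)}\prod_{l<i}\bigl(g_i^{q-1}-g_l^{q-1}\bigr).
\]
The exponent of $g_i$ in front is positive. So, for primitive $g$, the value $R_i(g)$ is a unit if and only if $g_i$ is the first unit coordinate of $g$. Let $S_j$ be the sum of the $R_i$ over the indices $i$ in the $j$-th block. For primitive $g$, exactly one $S_j(g)$ is a unit, and the corresponding block is primitive. The general case follows by homogeneity.
\end{proof}

\begin{definition}
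Let $W$ be a selector on $V=(K^n)^M$. Let $G$ be an anisotropic tuple of forms on $V$, of one positive degree and with coefficients in $\cO$. We say that $G$ \emph{controls} $W$ if, for all nonzero $z,y\in V$,
\[
v(G(z))\le v(G(y))\quad\Longrightarrow\quad v(z)\le v(y)\ \text{ and }\ v(W(z))\le v(W(y)).
\]
\end{definition}

By \eqref{eq monotone}, every gauge on $K^n$ controls the trivial selector, given by $M=1$ and $W_1=1$.

\begin{proposition}\label{prop step}
Let $W$ be a selector of degree $\sigma$ on $V=(K^n)^M$, controlled by a tuple $G$ of $r$ forms of degree $\alpha$. Let $S$ be as in Lemma \ref{lem first}. For $z=(z^1,\dots,z^m)\in V^m$, put
\[
\Gamma(z)=\bigl(G(z^1),\dots,G(z^m)\bigr),\qquad W'_{ij}(z)=S_i(\Gamma(z))\,W_j(z^i).
\]
Then:
\begin{enumerate}
\item $W'$ is a selector of degree $\sigma+s\alpha$ on $(K^n)^{mM}$;
\item if $z\neq 0$ and $S$ selects $i$ at $\Gamma(z)$, then $v(z^i)=v(z)$ and
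\[
v(W'(z))=s\,v(\Gamma(z))+v(W(z^i));
\]
\item for every gauge $H$ on $K^{mr}$, the tuple $H\circ\Gamma$ controls $W'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $z\ne0$, and let $S$ select $i$ at $\Gamma(z)$. Then $v(G(z^i))=v(\Gamma(z))$ is the least of the numbers $v(G(z^l))$. Since $G$ controls $W$, we get $v(z^i)\le v(z^l)$ and $v(W(z^i))\le v(W(z^l))$ whenever $z^l\ne0$. Both inequalities also hold when $z^l=0$, because either $W(0)=0$ or $W$ is constant.

For $l\ne i$ we have $v(S_l(\Gamma(z)))>v(S_i(\Gamma(z)))=s\,v(\Gamma(z))$. Hence the least valuation among the entries of $W'(z)$ is attained only at $(i,j)$, where $W$ selects $j$ at $z^i$. This proves (1) and (2).

For (3), suppose that $v(H(\Gamma(z)))\le v(H(\Gamma(y)))$. By \eqref{eq monotone}, $v(\Gamma(z))\le v(\Gamma(y))$. If $S$ selects $i$ at $\Gamma(z)$ and $l$ at $\Gamma(y)$, this says that $v(G(z^i))\le v(G(y^l))$. Thus $v(z^i)\le v(y^l)$ and $v(W(z^i))\le v(W(y^l))$, and we conclude by (2).
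\end{proof}

\begin{corollary}\label{cor selectors}
Suppose that $K^n$ has a gauge of type $(r,a,c)$. Let $m\ge1$ and $s\ge(mr-1)(q-1)+1$.
\begin{enumerate}
\item There is a selector $W$ of degree $sa$ on $(K^n)^m$ such that
\[
v(W(z))\in\{0,s,2s,\dots,(c-1)s\}\quad\text{for every primitive }z.
\]
\item Suppose that $K^{mr}$ also has a gauge of type $(r,a,c)$. Then, for every $\ell\ge0$, there is a selector $W$ of degree $\sigma=s(a+a^2+\dots+a^\ell)$ on $(K^n)^{m^\ell}$ such that $v(W(z))\le\sigma$ for every primitive $z$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), apply Proposition \ref{prop step} to the trivial selector. If $z$ is primitive, then $0\le v(\Gamma(z))<c$.

We prove (2) by induction on $\ell$, adding the claim that $W$ is controlled by a gauge $G$ of type $(r,\alpha,\alpha)$ with $\alpha=a^{\ell+1}$. For $\ell=0$, take the trivial selector. For the inductive step, apply Proposition \ref{prop step} with $H$ the given gauge on $K^{mr}$. If $z$ is primitive, then $0\le v(\Gamma(z))\le\alpha-1$. Therefore $v(W'(z))\le s\alpha+\sigma$, and $v(H(\Gamma(z)))<a(\alpha-1)+a=a\alpha$.
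\end{proof}

\section{Anisotropic forms of prescribed degree I}\label{sec one}
In the form behind \eqref{eq square}, each class of valuations modulo the degree is occupied by one norm form. A selector lets $m$ norm forms share $c$ classes, where $c$ does not depend on $m$. This section turns that observation into our first bound.

\begin{proposition}\label{prop count}
Suppose that $K^n$ has a gauge of type $(r,a,c)$. Let $m\ge1$, let $s\ge(mr-1)(q-1)+1$, and let $d\ge n+sa$. Then
\[
\varphi_d(K)\ge mn+(d-c)d\qquad\text{and}\qquad\varphi_d(K)\ge\frac{mnd}{2c}.
\]
\end{proposition}
\begin{proof}
Let $W$ be the selector of Corollary \ref{cor selectors}(1), and define
\[
F(z)=\sum_{j=1}^mN_{d-sa}(z_j)\,W_j(z).
\]
This is a form of degree $d$ in $mn$ variables. Let $z$ be primitive, and let $W$ select $j$ at $z$. Then $N_{d-sa}(z_j)$ is a unit and the other norms are integral. So the $j$-th term has smaller valuation than all the others, and $v(F(z))=v(W(z))$. It follows that $F$ is anisotropic, and that for $z\ne0$ the valuation of $F(z)$ is congruent modulo $d$ to an element of
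\[
\Sigma=\{0,s,\dots,(c-1)s\}.
\]
Note that $cs\le sa<d$.

For the first inequality, add to $F$ one form $\pi^tN_d$ in $d$ new variables for each $t\in\{0,\dots,d-1\}\smallsetminus\Sigma$. The nonzero summands have distinct valuations, so the sum is anisotropic.

For the second, let $\Theta$ be the set of integers $t_0+cst_1$ with $0\le t_0<s$ and $0\le t_1<\lfloor d/(cs)\rfloor$. The sets $t+\Sigma$, for $t\in\Theta$, are disjoint subsets of $\{0,\dots,d-1\}$. Hence $\sum_{t\in\Theta}\pi^tF(z^t)$ is anisotropic, where the $z^t$ are independent vectors of variables. Finally, $|\Theta|=s\lfloor d/(cs)\rfloor\ge d/(2c)$.
\end{proof}

\begin{theorem}\label{thm one}
Let $d\ge2$ and $k=1+\lfloor\log_pd\rfloor$. Then
\[
\varphi_d(K)\ge\frac{d^3}{4\cdot10^5\,e^4q^2k^3}.
\]
\end{theorem}
\begin{proof}
Since $d<p^k$, Proposition \ref{prop gauge} gives a gauge of type $(r,a,c)$ on $K^d$. Put $A=aqr$. Then $A\le1944e^3q^2k^2$ and $c\le12ek$, so $16Ac\le4\cdot10^5e^4q^2k^3$. It is enough to prove that $\varphi_d(K)\ge d^3/(16Ac)$.

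If $d<2A$, this follows from \eqref{eq square}. Otherwise, put
\[
m=\lfloor d/(2A)\rfloor,\qquad s=(q-1)mr,\qquad n=d-sa.
\]
Then $m\ge d/(4A)$. Also $sa\le Am\le d/2$, so $d/2\le n\le d$. The second inequality of Proposition \ref{prop count} gives the claim.
\end{proof}

The first half of Theorem \ref{thm intro} follows, using for the largest primes a computation that we carry out in \S\ref{ex large}.

\begin{corollary}\label{cor primes}
If $d$ is sufficiently large, then $\bQ_p$ is exceptional in degree $d$ for every prime $p\le\sqrt d/21$.
\end{corollary}
\begin{proof}
If $p\le d^{1/3}$, Theorem \ref{thm one} gives
\[
\frac{\varphi_d(\bQ_p)}{d^2}\ge\frac{d^{1/3}}{4\cdot10^5(1+\log_2d)^3},
\]
which exceeds $1$ for large $d$. If $d^{1/3}<p\le\sqrt d/21$, then $441p^2\le d<p^3$, and Proposition \ref{prop large} applies.
\end{proof}

\begin{remark}
The set of primitive vectors is compact, so anisotropy is an open condition on the coefficients of a form. By weak approximation, for large $d$ there is therefore a single nonsingular form of degree $d$ in $d^2+1$ variables, with coefficients in $\bZ$, which is anisotropic over $\bQ_p$ for all $p\le\sqrt d/21$.
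\end{remark}

\section{Anisotropic forms of prescribed degree II}\label{sec two}
The previous section pays a factor $q-1$ twice, once in the gauge and once in the selector. Here we remove the second factor when $p$ and $e$ are small. We replace each coordinate by a good approximation of $0$ or $1$, according to whether it is a unit, and we then use a selector defined over $\bQ_p$. The resulting polynomial is not homogeneous, and restoring homogeneity has a cost. Four rounds of selection are enough to cover it.

\begin{theorem}\label{thm two}
There is an absolute constant $C_0$ with the following property. Let $d\ge2$ and $k=1+\lfloor\log_pd\rfloor$. If $d\ge q\,(epk)^{C_0}$, then $K$ is exceptional in degree $d$.
\end{theorem}

We isolate two parts of the argument. The polynomial $E$ in the first one is a modulus-amplifying polynomial, familiar from circuit complexity \cite{BT}. The integer $h$ is still the one attached to $K$ by Lemma \ref{lem h}.

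\begin{lemma}\label{lem inhomogeneous}
Let $W$ be a selector of degree $\sigma$ on $(\bQ_p^n)^M$, such that the $p$-adic valuation of $W(x)$ is at most $\sigma$ for every primitive $x$. Let $L$ and $b$ be integers with $e\sigma<L\le n\le b$.

Then there is an anisotropic tuple $(Q_i)_{0\le i<2L^2}$ of forms over $K$ in $\lfloor n/L\rfloor Mn$ variables, where $Q_i$ is zero or has degree $b+hi$.
\end{lemma}
\begin{proof}
The monic polynomials $Y^L$ and $(Y-1)^L$ generate the unit ideal of $\bZ[Y]$. So there is $E\in\bZ[Y]$, of degree less than $2L$, with
\[
E\equiv0\pmod{Y^L},\qquad E\equiv1\pmod{(Y-1)^L}.
\]
For $z\in(\cO^n)^M$, let $X(z)$ be obtained by applying $u\mapsto E(u^h)$ to every coordinate. Let $x$ be obtained from $z$ by replacing the unit coordinates with $1$ and the others with $0$. Then $X(z)\equiv x\pmod{\pi^L}$. Define
\[
P(z)=\sum_{j=1}^MN_b(z_j)\,W_j(X(z)).
\]
Each monomial of $P$ has degree $b+hi$ for some $0\le i<2L^2$, because $\sigma<L$.

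If $z$ is not primitive, then $v(P(z))\ge b\ge n$. If $z$ is primitive, then so is $x$. Let $W$ select $j$ at $x$. Then $x_j\ne0$, so $N_b(z_j)$ is a unit. Also $v(W_j(x))\le e\sigma<L$, and $v(W_l(x))>v(W_j(x))$ for $l\ne j$. Since $W(X(z))\equiv W(x)\pmod{\pi^L}$, we conclude that $0\le v(P(z))<L$.

Now let $t=\lfloor n/L\rfloor$, and put
\[
Q(z^0,\dots,z^{t-1})=\sum_{l=0}^{t-1}\pi^{lL}P(z^l).
\]
Suppose that $(z^0,\dots,z^{t-1})$ is primitive, and let $l$ be the least index with $z^l$ primitive. The $l$-th term has valuation less than $(l+1)L\le n$. The earlier terms have valuation at least $n$, and the later ones at least $(l+1)L$. So $Q$ vanishes at no primitive vector. Its homogeneous components $Q_i$ therefore have no common primitive zero, and hence no common nontrivial zero.
\end{proof}

\begin{lemma}\label{lem homogenize}
Suppose that, for every $y\ge y_0$, there is an anisotropic form $\Phi_y$ of degree $hy$ on $K^N$. Let $(Q_i)_{0\le i<2L^2}$ be an anisotropic tuple on $K^N$, where $Q_i$ is zero or has degree $b+hi$. Put $\beta=h(y_0+2L^2)$.

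Then, for every integer $w\ge2L$, there is an anisotropic form of degree $w(b+\beta)$ on $K^N$.
\end{lemma}
\begin{proof}
The $2L^2$ forms $Q_i\,\Phi_{y_0+2L^2-i}$ are zero or have degree $b+\beta$, and they have no common nontrivial zero. By \eqref{eq square}, there is an anisotropic form of degree $w$ in $2L^2$ variables. We substitute the former into the latter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm two}]
Call a quantity \emph{small} if it is at most a power of $epk$ with an absolute exponent. As $epk\ge2$, absolute constants are small, and so are sums and products of two small quantities. The proof has three steps.

\textbf{Step 1.} We choose the parameters.

By Proposition \ref{prop gauge} applied to $\bQ_p$, the space $\bQ_p^d$ has a gauge of type $(r,a,c)$ with $r$ and $a$ small. Put
\[
\Lambda=8epra^4,\qquad m=3201\Lambda^3,\qquad L=\Lambda m,\qquad M=m^4=3201L^3 .
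\]
Put also $y_0=4608e^2(3k)^2$ and $\beta=h(y_0+2L^2)$. The numbers $L$ and $y_0$ are small, and $h\le27eq$. So $20L\beta\le q\,(epk)^{C_0}$ for an absolute constant $C_0$, and we may assume that
\begin{equation}\label{eq assumption}
d\ge20L\beta .
\end{equation}
Let $n=\lfloor d/(20L)\rfloor$. Then $L\le n\le d$, $n\ge d/(40L)$, and $mr\le L\le d$.

\textbf{Step 2.} We construct anisotropic forms in $N=d^2+1$ variables, of degree $w(b+\beta)$, for all $b\ge n$ and $w\ge2L$.

Apply Corollary \ref{cor selectors}(2) over $\bQ_p$, with $\ell=4$ and $s=(p-1)mr$. It gives a selector on $(\bQ_p^n)^M$ of degree $\sigma\le4pmra^4$, so that $e\sigma<L$. Lemma \ref{lem inhomogeneous} then gives an anisotropic tuple $(Q_i)$, whose number of variables is
\[
\lfloor n/L\rfloor Mn\ \ge\ \frac{Mn^2}{2L}\ \ge\ \frac{3201L^3d^2}{3200L^3}\ >\ d^2 .
\]
We set all but $N$ of the variables equal to zero. Since $N\le d^3<p^{3k}$, Corollary \ref{cor fillers} provides the forms $\Phi_y$ on $K^N$ for all $y\ge y_0$. Lemma \ref{lem homogenize} now gives the required forms.

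\textbf{Step 3.} We reach the degree $d$.

Choose integers $b_1,b_2\in[n,n+h)$ with $b_1\equiv-d$ and $b_2\equiv d\pmod h$. Multiplying two of the forms from Step 2, we obtain an anisotropic form $F$ on $K^N$ of degree
\[
\delta=2L(b_1+\beta)+(2L+1)(b_2+\beta).
\]
As $h$ divides $\beta$, we have $\delta\equiv d\pmod h$. By \eqref{eq assumption},
\[
\delta\le5L(n+2\beta)\le\frac d4+\frac d2,\qquad\text{so}\qquad d-\delta\ge\frac d4\ge hy_0 .
\]
Thus $F\cdot\Phi_{(d-\delta)/h}$ is an anisotropic form of degree $d$ in $d^2+1$ variables.
\end{proof}

The second half of Theorem \ref{thm intro} is the case $p=2$, $e=1$ of the following corollary.

\begin{corollary}\label{cor fields}
There is an absolute constant $C$ such that, for all sufficiently large $d$, every $p$-adic field with $ep\le\log d$ and $q\le d/(\log d)^C$ is exceptional in degree $d$.
\end{corollary}
\begin{proof}
For large $d$ we have $epk\le(\log d)(1+\log_2d)\le(\log d)^3$. Take $C=3C_0$ and apply Theorem \ref{thm two}.
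\end{proof}

\section{Two examples}\label{sec examples}
We end by running the construction of Section \ref{sec one} with two gauges that are smaller than those of Proposition \ref{prop gauge}. By the first inequality of Proposition \ref{prop count}, the field is exceptional in degree $d$ whenever
\begin{equation}\label{eq criterion}
d\ge n+sa\qquad\text{and}\qquad mn>cd .
\end{equation}

\subsection{A form of prime degree over $\bQ_2$}
Terjanian's example \cite{Ter} is based on the quartic
\[
\tau(x,y,z)=x^4+y^4+z^4-x^2y^2-y^2z^2-z^2x^2-xyz(x+y+z).
\]
It is congruent to $1$ modulo $4$ at every primitive vector, as one checks according to the number of odd coordinates. It is divisible by $16$ at the other integral vectors. So the sum $G$ of three copies of $\tau$ in disjoint variables is a gauge of type $(1,4,2)$ on $\bQ_2^9$.

Take $n=9$, $m=s=20$ and $d=89$. The form in the proof of Proposition \ref{prop count} is
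\[
F(z_1,\dots,z_{20})=\sum_{j=1}^{20}N_9(z_j)\,G(z_j)^{21-j}\prod_{l<j}\bigl(G(z_j)-G(z_l)\bigr).
\]
It has $180$ variables, and its values at nonzero vectors have valuation $0$ or $20$ modulo $89$. Filling the other $87$ classes with norm forms gives an anisotropic form of degree $89$ in $180+87\cdot89=89^2+2$ variables.

\subsection{Primes of size comparable to $\sqrt d$}\label{ex large}
When $d<p^3$, three products of power sums are enough.

\begin{proposition}\label{prop large}
If $406p^2\le d<p^3$, then $\bQ_p$ is exceptional in degree $d$.
\end{proposition}
\begin{proof}
The hypothesis forces $p>406$. Let $n<p^3$, and put $P_j(z)=\sum_{i=1}^nz_i^{(p-1)j}$. We claim that
\[
G=(P_1P_6,\ P_2P_5,\ P_3P_4)
\]
is a gauge of type $(3,7(p-1),5)$ on $\bQ_p^n$. Let $z$ be primitive, with exactly $t$ unit coordinates. Its other coordinates contribute multiples of $p^3$ to each $P_j(z)$, and $v(5!\,t)\le2$. By Lemma \ref{lem interpolation}, with $r=3$ and $\mu=1$, at most two of $P_1(z),\dots,P_6(z)$ are divisible by $p^3$. So one of the three products has valuation at most $4$, as claimed.

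Take $m=10$ and $s=29(p-1)+1$. With $a=7(p-1)$, we have $sa<203p^2\le d/2$. Then $n=d-sa$ satisfies $d/2<n<p^3$. Hence $mn>5d$, and \eqref{eq criterion} holds.
\end{proof}

\begin{thebibliography}{AxK65}

\bibitem[Ale85]{Ale} Y. Alemu, \emph{On zeros of forms over local fields}, Acta Arith. \textbf{45} (1985), 163--171.

\bibitem[AK81]{AK} G. I. Arkhipov and A. A. Karatsuba, \emph{Local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 948--961.

\bibitem[Art65]{Art} E. Artin, \emph{The collected papers of Emil Artin} (S. Lang and J. Tate, eds.), Addison-Wesley, 1965, Preface.

\bibitem[Ax65]{Ax} J. Ax, \emph{A field of cohomological dimension $1$ which is not $C_1$}, Bull. Amer. Math. Soc. \textbf{71} (1965), 717.

\bibitem[AxK65]{AxK} J. Ax and S. Kochen, \emph{Diophantine problems over local fields I}, Amer. J. Math. \textbf{87} (1965), 605--630.

\bibitem[BT94]{BT} R. Beigel and J. Tarui, \emph{On ACC}, Comput. Complexity \textbf{4} (1994), 350--366.

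\bibitem[BK25]{BK} L. Beneish and C. Keyes, \emph{Effective Bertini theorems and zeros of $p$-adic forms of degrees $7$ and $11$}, arXiv:2508.20192.

\bibitem[Bro66]{Bro} J. Browkin, \emph{On forms over $p$-adic fields}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{14} (1966), 489--492.

\bibitem[Brn78]{Brn} S. S. Brown, \emph{Bounds on transfer principles for algebraically closed and complete discretely valued fields}, Mem. Amer. Math. Soc. \textbf{15} (1978), no. 204.

\bibitem[Brw84]{Brw} W. D. Brownawell, \emph{On $p$-adic zeros of forms}, J. Number Theory \textbf{18} (1984), 342--349.

\bibitem[Dum13]{Dum} J. H. Dumke, \emph{$p$-adic zeros of quintic forms}, arXiv:1308.0999.

\bibitem[HB10]{HB} D. R. Heath-Brown, \emph{Artin's conjecture on zeros of $p$-adic forms}, Proceedings of the International Congress of Mathematicians, Hyderabad, 2010; arXiv:1002.3754.

\bibitem[LL65]{LL} R. R. Laxton and D. J. Lewis, \emph{Forms of degrees $7$ and $11$ over $\mathfrak p$-adic fields}, Proc. Sympos. Pure Math. \textbf{8}, Amer. Math. Soc., 1965, 16--21.

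\bibitem[LM83]{LM} D. J. Lewis and H. L. Montgomery, \emph{On zeros of $p$-adic forms}, Michigan Math. J. \textbf{30} (1983), 83--87.

\bibitem[Ter66]{Ter} G. Terjanian, \emph{Un contre-exemple \`a une conjecture d'Artin}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{262} (1966), A612.

\bibitem[Zah08]{Zah} J. Zahid, \emph{Zeros of $p$-adic forms}, arXiv:0807.2079.

\end{thebibliography}
\end{document}
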